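# Finite and infinite heat conductivity for the three-phonon Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the linearized Peierls–Boltzmann equation of a three-dimensional monatomic crystal, with three acoustic branches and three-phonon collisions only. The force constants have a finite, sufficiently large range. For almost every crystal of cubic symmetry in which every phonon is able to collide, we prove that energy is the only collisional invariant and that the heat conductivity is finite and positive. The conductivity is of order $1/T$ at high temperature and exponentially large at low temperature, and the diffusive limit is the heat equation. For almost every lattice of springs on which no point symmetry is imposed, we prove that the conductivity is infinite, whatever the cubic anharmonicity. This establishes, for the full collision operator, the dichotomy suggested by the relaxation time estimates of Pomeranchuk and Herring.

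## 1. Introduction

In a pure insulating crystal, heat is carried by lattice vibrations, and only the anharmonicity of the atomic forces resists its flow. Peierls [Pe] explained in 1929 how this resistance should arise from collisions of three phonons, and his Boltzmann equation is still the basis of conductivity calculations. Whether it gives a finite answer for a crystal that supports sound waves is a delicate question, for which only heuristic answers seem to be available. See [BLR, S1] for background.

Place an atom of unit mass at each site of a lattice $\Lambda\subset\mathbb R^3$, with displacement $u_x\in\mathbb R^3$ and momentum $p_x$. Write $\nabla_{x'}u_x=u_{x+x'}-u_x$. To third order, the energy is

$$H=\frac12\sum_x|p_x|^2+\frac14\sum_{x,x'}\nabla_{x'}u_x\cdot K_{x'}\nabla_{x'}u_x+\sum_{x,x_1,x_2,x_3}\Psi_{x_1x_2x_3}(\nabla_{x_1}u_x,\nabla_{x_2}u_x,\nabla_{x_3}u_x).$$

We assume that $H$ is invariant under inversion and that the force constants $K,\Psi$ vanish beyond a range $R$. Let $\mathbb T^3$ be the dual torus of $\Lambda$, and let $|k|$ be the distance from $k$ to $0$. The force constants are encoded in

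$$D(k)=\sum_x(1-\cos k\cdot x)K_x,\qquad V(k,y,z)=-i\sum\Psi_{x_1x_2x_3}(e^{ik\cdot x_1}-1)(e^{iy\cdot x_2}-1)(e^{iz\cdot x_3}-1).$$

The matrix $D$ is real, symmetric and even. The vertex $V$ is a real odd trigonometric polynomial with values in trilinear forms. It is symmetric under simultaneous permutations of the wave vectors and the arguments, and it vanishes when $k$, $y$ or $z$ is zero. Every polynomial with these properties is a vertex.

We call $D$ *stable* if $D(k)\ge c|k|^2$ for some $c>0$. Its eigenvalues are then $\omega_1^2\le\omega_2^2\le\omega_3^2$, with $\omega_j\asymp|k|$. The unit eigenvectors $e_j(k)$ are the polarizations, and $v=\nabla\omega$ is the group velocity.

At temperature $T$, write the phonon density as the Bose distribution plus $w^2\phi$, where $w=1/(2\sinh(\omega/2T))$. The linearized equation is

$$\partial_t\phi+v\cdot\nabla_x\phi=-L\phi. \tag{1.1}$$

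The operator $L$ acts in the space $\mathcal H=L^2(w^2dk)$ of functions of $(k,j)$. Its quadratic form is [S1, Z]

$$Q(\phi)=\sum_{j,j',j''}\int dk\,dk'\;\Gamma\,\delta(\omega+\omega'-\omega'')\,(\phi+\phi'-\phi'')^2,\qquad \Gamma=\frac{|V(k,k',-k'')(e,e',e'')|^2}{\omega\omega'\omega''}\,ww'w''. \tag{1.2}$$

Here $k''=k+k'$ in $\mathbb T^3$, so umklapp collisions are included. Numerical factors are absorbed in $V$. For $\xi\in\mathbb R^3$, the heat current is $J_\xi=\omega\,\xi\cdot v\in\mathcal H$, and the conductivity is

$$\kappa(\xi)=T^{-2}\sup_{\phi}\,\big[\,2\langle J_\xi,\phi\rangle-Q(\phi)\,\big]. \tag{1.3}$$

The supremum is over real Borel functions in $\mathcal H$. When $Q$ is closed and densely defined, (1.3) equals the Green–Kubo integral $T^{-2}\int_0^\infty\langle J_\xi,e^{-tL}J_\xi\rangle dt$.

The difficulty lies with long waves. Pomeranchuk [Po] observed that in an isotropic solid, long longitudinal waves are damped so weakly that $\kappa$ should be infinite. Herring [He] pointed out that in an anisotropic crystal they can be absorbed near points where two branches touch. He estimated their damping rate as $|k|^2$ in the most symmetric crystals, and as $|k|^3$ or $|k|^4$ in the others. The integral of the inverse rate converges only in the first case. These estimates do not decide (1.3), because collisions also return current to the partner phonons, and because $L$ might have unnoticed zero modes.

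In this paper we prove both alternatives. For generic cubic crystals satisfying a kinematic condition, $\kappa$ is finite and has the temperature dependence predicted by Peierls (Theorem 1 in Section 3). For these crystals (1.1) leads to Fourier's law (Theorem 2). For generic lattices of springs, $\kappa$ is infinite (Theorem 3).

The closest rigorous results concern one phonon branch and four-phonon collisions. Spohn [S2] classified their invariants. Bricmont and Kupiainen [BK] proved a spectral gap, diffusive relaxation and Fourier's law for a pinned lattice, which has no sound waves. As they do, and as Grad [Gr] did for gases, we obtain coercivity from a compactness statement and a classification of invariants. For the Fermi–Pasta–Ulam chain, anomalous transport is proved in [LS, MM], and nonlinear stability in [GLM, MX].

Less is known for three-phonon collisions. Spohn [S1] imposes an ergodicity condition, which can fail [RST], and in [S3] he records the classification of invariants as open already for one branch. We know of no earlier proof that (1.3) is finite for an acoustic crystal. Our results concern the linearized equation and generic force constants. We do not derive (1.1) from the Hamiltonian dynamics.

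## 2. The collision term

We first write (1.2) symmetrically. For $a=\pm j$, set
$$\Omega_a(k)=\pm\omega_j(k),\qquad \Phi_a(k)=\pm\phi_j(\pm k),\qquad e_a=e_j,\qquad v_a=\nabla\Omega_a .$$
A *mode* is a pair $(k,a)$. It is *simple* if $k\ne0$ and $\omega_j(k)^2$ is a simple eigenvalue. It is *regular* if, in addition, $\det\operatorname{Hess}\Omega_a(k)\neq0$.

A *collision* is a triple of modes $(k,a),(y,a'),(z,a'')$ such that
$$k+y+z=0,\qquad \Omega+\Omega'+\Omega''=0 .$$
Primes indicate evaluation at the second and third mode. The collisions whose modes are simple and whose velocities are not all equal form a five-dimensional manifold $\Sigma$. The meaning of (1.2) is

$$Q(\phi)=\int_\Sigma(\Phi+\Phi'+\Phi'')^2d\rho,\qquad d\rho=\tfrac16\,\Gamma\,\delta(\Omega+\Omega'+\Omega'')\,dk\,dy. \tag{2.1}$$

Here $\delta(F)$ is surface measure on $\{F=0\}$ divided by $|\nabla F|$. The measure $\rho$ is invariant under permutations of the modes and under reversal of all signs. Since $w\asymp1/\omega$ and $|V|\le C|k||y||z|$,

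$$\Gamma\asymp\frac{|V(k,y,z)(e,e',e'')|^2}{|k|^2|y|^2|z|^2}\le C. \tag{2.2}$$

Throughout, $C$ and $c$ are positive constants whose values may change.

For the rest of this section, $\Lambda$ is one of the three cubic lattices and $G$ is the group of the 48 signed permutation matrices. Let $\mathcal D$ and $\mathcal V$ be the spaces of those $D$ and $V$ of range $R$ that are covariant under $G$. Let $\mathcal V^0\subset\mathcal V$ consist of the vertices for which $q\cdot\nabla_kV(0,y,z)(e,\cdot,\cdot)$ is symmetric in $q$ and $e$. Invariance under rigid rotations ties the antisymmetric part of this expression to $D$, and adding an element of $\mathcal V^0$ respects that constraint.

Given $k\ne0$, $E\ne0$ and $a',a''$, put

$$F(y)=E+\Omega_{a'}(y)+\Omega_{a''}(z),\qquad z=-k-y. \tag{2.3}$$

Our kinematic assumption says that every phonon is able to collide:

**(K)** *For every $k\neq0$ and $E=\omega_j(k)$, there are $a',a''$ such that $F$ takes both signs.*

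This is automatic unless $D(k)$ is a multiple of the identity. If $E<\omega_3(k)$, take $(a',a'')=(1,-3)$; then $F(0)<0<F(-k)$. If $E=\omega_3(k)>\omega_1(k)$, take $(-1,-3)$; then $F(-k)>0$. With $e=e_3(k)$ we have
$$\omega_3(k+y)\ge (e\cdot D(k+y)e)^{1/2}=E+\ell\cdot y+O(|y|^2)$$
for some vector $\ell$. Hence $F(y)<0$ for small $y\ne0$ with $\ell\cdot y\ge0$.

For example, nearest neighbour central springs on the face-centred lattice give
$$D_{11}=4(2-\cos k_1\cos k_2-\cos k_1\cos k_3),\qquad D_{12}=4\sin k_1\sin k_2,$$
and cyclically. The traceless part of this matrix has norm at least $c|k|^2$. So (K) holds in a neighbourhood of it in $\mathcal D$.

**Proposition 2.1.** *There is $R_0$, depending only on $\Lambda$, such that the following holds for $R\ge R_0$, for almost every stable $D\in\mathcal D$ satisfying* (K), *for every $V_0\in\mathcal V$, and for almost every $V\in V_0+\mathcal V^0$.*

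(a) *The form $Q$ is closed and densely defined in $\mathcal H$.*

(b) *If $\phi\in L^2(dk)$ and $Q(\phi)=0$, then $\phi$ is a multiple of $\omega$.*

(c) *For all $\phi\in L^2(dk)$,*
$$\inf_{\lambda}\|\phi-\lambda\omega\|^2_{L^2(dk)}\le C\,Q(\phi). \tag{2.4}$$

The norm in (2.4) is weaker than that of $\mathcal H$ by a factor $|k|$. Thus (2.4) expresses Herring's damping rate $|k|^2$.

We next describe the generic properties that the proof uses. Dimensions are those of semialgebraic sets, the torus being coordinatized by sines and cosines. Given $k,E,a',a''$ and a unit vector $e$, call $y$ *resonant* if $F(y)=0$. Call a resonant point *good* if

1. the modes $(y,a')$ and $(z,a'')$ are regular;
2. $v'\ne v''$;
3. $V(k,y,z)(e,e',e'')\neq0$.

We also need four numbers attached to a fourfold axis. Fix $k_*=(0,0,t_*)$ with $t_*>0$ small. Its stabilizer $G_*$ is the symmetry group of the square, so $D(k_*)=\operatorname{diag}(d_T,d_T,d_L)$. Suppose that $d_T\ne d_L$. Near $k_*$, project $\mathbb R^2\times\{0\}$ onto the spectral subspace of the two eigenvalues close to $d_T$, and take the isometric part of this map. This identifies the restriction of $D(k)^{1/2}$ with an analytic, $G_*$-covariant, symmetric $2\times2$ matrix $h(k)$.

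Let $\sigma_1,\sigma_3$ be the real Pauli matrices, and write $k=(r\cos\theta,r\sin\theta,t)$. Covariance gives

$$h=m(k)I+r^2\big(\alpha_3(t)\cos2\theta\;\sigma_3+\alpha_1(t)\sin2\theta\;\sigma_1\big)+O(r^4), \tag{2.5}$$

with $m$ even in $(k_1,k_2)$. We write $\alpha_i=\alpha_i(t_*)$.

Let $M(e,q)$ be the restriction to $\mathbb R^2$ of the bilinear form $q\cdot\nabla_kV(0,k_*,-k_*)(e,\cdot,\cdot)$. It is symmetric, because $V$ is odd and permutation symmetric. By covariance, its traceless part is

$$\beta_3(e_1q_1-e_2q_2)\,\sigma_3+\beta_1(e_1q_2+e_2q_1)\,\sigma_1, \tag{2.6}$$

where the subscripts on $e$ and $q$ now denote coordinates.

The following lemma is proved at the end of the paper.

**Lemma 2.2.** *For $R\ge R_0$, almost every stable $D\in\mathcal D$, every $V_0\in\mathcal V$ and almost every $V\in V_0+\mathcal V^0$:*

(a) *Almost every mode is simple. For all $k\ne0$, $E\ne0$, $e$, $a'$ and $a''$, the resonant points that are not good form a set of dimension at most one.*

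(b) *For every $\delta>0$, the collisions with $\max(|k|,|y|,|z|)\ge\delta$ have finite $\rho$-measure.*

(c) *$d_T\ne d_L$ and $\alpha_1\alpha_3\beta_1\beta_3\ne0$.*

From now on we fix such $D$ and $V$, with $D$ satisfying (K). The lemma has two immediate consequences.

First, a closed semialgebraic set of dimension at most one cannot disconnect $\mathbb T^3$. Therefore *for every $k\neq0$, every $E=\omega_j(k)$ and every $e$, there is a good point* for some $a',a''$.

Second, call a collision *good* if its three modes are regular, its velocities are pairwise distinct, and $\Gamma>0$. Apply Lemma 2.2(a) to each of the three modes in turn. The other collisions then form a set of dimension at most four, so *almost every collision in $\Sigma$ is good*.

The next lemma makes Herring's mechanism quantitative.

**Lemma 2.3.** *There is $\delta>0$ such that*
$$\int_{|k|\le\delta}\phi^2dk\le C\,Q(\phi)+C\int_{|k|\ge\delta}\phi^2dk. \tag{2.7}$$
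*Moreover, there are branches $j_-,j_+$ such that, for each $j$, the collisions with $(a,a',a'')=(j,j_-,-j_+)$ have positive measure.*

**Proof.** Let $\omega_\pm=m\pm\Delta$ be the eigenvalues of $h$, and let $j_\pm$ be their branches. By (2.5), $\Delta/r^2$ is a smooth positive function of $(r,\theta,t)$ near $k_*$. Hence $\omega_\pm\in C^{1,1}$ there, and $\nabla\omega_\pm(k_*)=(0,0,u)$ for some $u$.

Write $q=|q|\hat q$. The matrix $D(q)/|q|^2$ is smooth along rays, so the radial derivative of $\omega_j$ is at least some $c_0>0$ for small $q$. Take a small ball $\mathcal N$ around $k_*$ on which $|\nabla\omega_\pm-(0,0,u)|\le c_0/4$. We choose $\delta$ after $\mathcal N$.

Let $\mathcal A$ be the set of simple modes $(q,j)$, $j>0$, with polarization $e$, such that
$$|q|\le\delta,\qquad e_3^2\le\tfrac12,\qquad \hat q_3^2\le\tfrac12,\qquad uq_3\le0 .$$
A unit vector has at most one coordinate whose square exceeds $\frac12$. So the images of $\mathcal A$ under $G$ cover almost all modes with $|q|\le\delta$, and it suffices to estimate $\phi$ on $\mathcal A$.

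Consider the collisions in which $(q,j)\in\mathcal A$ is absorbed by $(k,j_-)$ to give $(k+q,j_+)$, with $k$ in the ball concentric with $\mathcal N$ and of half its radius. Their resonance function is
$$F=\omega_j(q)+\omega_-(k)-\omega_+(k+q)=g(k)-2\Delta(k),\qquad g(k)=\omega_j(q)-\omega_+(k+q)+\omega_+(k).$$
Since $uq_3\le0$, we have $g\asymp|q|$. Also $|\nabla g|\le C|q|$. Thus, for each $\theta$ and each $t$ near $t_*$, the function $F$ has a zero in $r$. At any zero, $r\asymp|q|^{1/2}$ and $\partial_rF\asymp-r$. It follows that
$$\int\delta(F)\,r\,dr\asymp1. \tag{2.8}$$

We now bound $\Gamma$ from below. At these zeros $|q|\ll r$. So the two polarizations are close to the eigenvectors $f_\mp$ of $\alpha_3\cos2\theta\,\sigma_3+\alpha_1\sin2\theta\,\sigma_1$. Taylor's formula shows that the vertex equals $|q|\,(M(e,\hat q)(f_-,f_+)+o(1))$. The error is uniformly small when $\mathcal N$ and $\delta$ are small.

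Write (2.6), with $\hat q$ in place of $q$, as $M_3\sigma_3+M_1\sigma_1$. Then
$$|M(f_-,f_+)|=\frac{|M_3\alpha_1\sin2\theta-M_1\alpha_3\cos2\theta|}{(\alpha_3^2\cos^22\theta+\alpha_1^2\sin^22\theta)^{1/2}},$$
and
$$M_1^2+M_3^2\ge c\,(e_1^2+e_2^2)(\hat q_1^2+\hat q_2^2)\ge c/4 .$$
By (2.2), $\Gamma\ge c$ for half of the angles $\theta$. With (2.8), this shows that the restriction of $\rho$ to our collisions has a marginal in $q$ of density at least $c$ on $\mathcal A$. In particular, the last claim of the lemma holds.

The other two marginals have bounded densities. Indeed, fix either $k$ or $k+q$, and fix $\hat q$ with $u\hat q_3\le0$. Then $\partial F/\partial|q|\ge c_0/2$, so that $\int\delta(F)\,dq\le C\delta^2$. Now integrate the inequality
$$\phi_j(q)^2\le3(\Phi+\Phi'+\Phi'')^2+3\Phi'^2+3\Phi''^2$$
over these collisions. Since $\pm\mathcal N\subset\{|k|\ge\delta\}$ for small $\delta$, we get (2.7). $\square$

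**Proof of Proposition 2.1.** (a) Let $\pi,\pi',\pi''$ be the projections from $\Sigma$ to $k,y,z$. At a good collision all three are submersions, so the marginals of $\rho$ are absolutely continuous. Thus $Q$ is well defined on equivalence classes, and it is closed by Fatou's lemma. By Lemma 2.2(b), its domain contains the bounded functions that vanish near $0$.

(b) Since $\Gamma>0$ almost everywhere, we have
$$\Phi+\Phi'+\Phi''=0\quad\text{a.e. on }\Sigma. \tag{2.9}$$
The tangent space of $\Sigma$ consists of the $(h,h',h'')$ with
$$h+h'+h''=0,\qquad v\cdot h+v'\cdot h'+v''\cdot h''=0. \tag{2.10}$$

*Step 1: $\Phi_a$ is smooth near each regular mode $(k,a)$.* Choose a good point for this mode. Near it, the resonant points form a surface. The maps $y\mapsto v'$ and $y\mapsto v''$ are immersions of that surface, because the partners are regular. Hence, given $\eta\ne0$, we can move along the surface to a good collision at which neither $v-v'$ nor $v-v''$ lies in $\mathbb R\eta$.

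By (2.10), the covector $\pi^*\eta$ lies in the range of $\pi'^*$ only if $\eta\in\mathbb R(v-v'')$. It lies in the range of $\pi''^*$ only if $\eta\in\mathbb R(v-v')$. For a submersion, the wave front set of a pullback is the pullback of the wave front set [H2, §8.2]. Therefore (2.9) shows that $(k,\eta)$ is not in the wave front set of $\Phi_a$. Since $\eta$ was arbitrary, the claim follows.

*Step 2: near the three modes of a good collision,*
$$\Phi_a(k)=\lambda\Omega_a(k)+\zeta\cdot k+\text{const}, \tag{2.11}$$
*with the same $\lambda\in\mathbb R$ and $\zeta\in\mathbb R^3$ for all three.* As in [S2], we compare the Hessians of $\Phi$ and $\Omega$. By (2.9) and (2.10), there are smooth functions $\lambda,\zeta$ on $\Sigma$, near the collision, such that
$$\nabla\Phi=\zeta+\lambda v,\qquad\nabla\Phi'=\zeta+\lambda v',\qquad\nabla\Phi''=\zeta+\lambda v''.$$
Differentiate along the tangent vector $X=(h,-h,0)$, where $h\perp v-v'$. The third equation gives $d\zeta(X)=-d\lambda(X)v''$. The first then gives
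$$(\operatorname{Hess}\Phi-\lambda\operatorname{Hess}\Omega)\,h=d\lambda(X)\,(v-v'').$$
This matrix maps a plane into a line, so it is singular. Thus $\lambda$ is a root of a cubic polynomial that depends only on $k$. Hence $\lambda$ is locally constant on the fibres of $\pi$, and likewise on those of $\pi'$.

We claim that a smooth function $f$ with this last property is locally constant. Otherwise, near a point where $df\ne0$, the function $f$ is both a function of $k$ and a function of $y$. Its four-dimensional level set is then an open subset of a product $S\times S'$ of two surfaces. On that set,
$$\Omega_a(k)+\Omega_{a'}(y)+\Omega_{a''}(-k-y)=0 .$$
Differentiating once along each factor shows that $\operatorname{Hess}\Omega''$ vanishes on a pair of planes. This is impossible for a nondegenerate form on $\mathbb R^3$.

So $\lambda$ is constant. Then $\zeta=\nabla\Phi-\lambda v=\nabla\Phi'-\lambda v'$ is constant too, by the same claim. This proves (2.11).

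*Step 3: the global form.* By Step 1, every regular mode belongs to a good collision, so (2.11) holds near it. The coefficients are unique there, since $\Omega_a$ is not affine.

Now take any $k_0\ne0$ and any $a>0$, possibly at a band crossing. Choose a good point $y_0$ for $E=\omega_a(k_0)$. Since $\nabla_yF\ne0$ at $y_0$, every $k$ near $k_0$ has a resonant surface passing near $y_0$. Almost all the resulting collisions are good. In particular, regular modes are dense near $k_0$.

By Step 2, the two partners satisfy (2.11) near $y_0$ and $-k_0-y_0$, with the same $\lambda$ and $\zeta$. Substituting in (2.9), we find that (2.11) holds almost everywhere near $k_0$ as well, again with unique coefficients.

The complement of the reciprocal lattice in $\mathbb R^3$ is connected. So each branch satisfies (2.11) with a single set of coefficients, and periodicity forces $\zeta=0$. This is where umklapp collisions enter. Thus $\phi_j=\lambda_j\omega_j+\gamma_j$.

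Finally, use the collisions of Lemma 2.3. Step 2 gives $\lambda_j=\lambda_{j_-}$ for all $j$. Then (2.9) gives $\gamma_j=\gamma_{j_+}-\gamma_{j_-}$ for all $j$. So the $\gamma_j$ are equal, and hence zero.

(c) We first construct a compact operator $\mathcal K$ on $L^2(dk)$, with values in a finite sum of copies of $L^2(dk)$, such that
$$\|\phi\|_{L^2}^2\le C\,Q(\phi)+C\|\mathcal K\phi\|^2. \tag{2.12}$$

With $\delta$ as in Lemma 2.3, consider the compact set
$$\mathcal M=\{(k,E,e):\ |k|\ge\delta,\ E>0,\ |e|=1,\ D(k)e=E^2e\}.$$
Fix $(k_0,E_0,e_0)\in\mathcal M$ and a good point $y_0$ for it. Let $\chi(k,y)\ge0$ be a smooth cutoff with small support and $\chi(k_0,y_0)=1$. Put $\psi(k,y)=\Omega_{a'}(y)+\Omega_{a''}(-k-y)$ and
$$(T_jf)(k)=\int\chi\,\delta(\omega_j(k)+\psi)\,f(y)\,dy .$$
Since $\nabla_y\psi\ne0$, Fourier inversion gives, for smooth $f$,
$$T_jf=\frac1{2\pi}\int_{\mathbb R} e^{i\tau\omega_j}S_\tau f\,d\tau,\qquad (S_\tau f)(k)=\int e^{i\tau\psi}\chi f\,dy .$$

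Hörmander's theorem [H1] states that such an operator on $L^2(\mathbb R^n)$ has norm at most $C(1+|\tau|)^{-n/2}$ if $\det\partial_k\partial_y\psi\ne0$ on the support of $\chi$. Here $n=3$ and $\partial_k\partial_y\psi=\operatorname{Hess}\Omega''$. So the $\tau$-integral converges absolutely in operator norm. Each $S_\tau$ is Hilbert–Schmidt, and therefore $T_j$ is compact on $L^2$.

No smoothness of $\omega_j$ was used, so this applies at band crossings too. Exchanging $y$ and $z$ shows that the analogous operator $T_j'$, acting on functions of $z$, is also compact.

Let $\mathcal O$ be the set of simple modes $(k,j)$ for which $(k,\omega_j(k),\pm e_j(k))$ lies in a small neighbourhood of $(k_0,E_0,e_0)$. For these modes, $c\le T_j1\le C$, and $\Gamma\ge c$ on the support of $\chi$. Moreover,
$$(T_j1)\,\phi_j=\int\chi\,\delta(\omega_j+\psi)(\Phi+\Phi'+\Phi'')\,dy-T_j\Phi_{a'}-T_j'\Phi_{a''}.$$
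The Schwarz inequality gives
$$\int_{\mathcal O}\phi^2\le C\,Q(\phi)+C\sum_j\big(\|T_j\Phi_{a'}\|^2+\|T'_j\Phi_{a''}\|^2\big).$$
Covering $\mathcal M$ by finitely many such neighbourhoods and adding (2.7), we obtain (2.12).

If (2.4) failed, there would be unit vectors $\phi_n\perp\omega$ in $L^2$ with $Q(\phi_n)\to0$. Along a subsequence, $\mathcal K\phi_n$ converges. By (2.12) applied to differences, $\phi_n$ then converges in $L^2$. The limit is a unit vector orthogonal to $\omega$, and it has $Q=0$ by Fatou's lemma. This contradicts (b). $\square$

## 3. Results

By Proposition 2.1(a), the form $Q$ defines a self-adjoint operator $L\ge0$ in $\mathcal H$. The forms at different temperatures are comparable, so the exceptional set of force constants does not depend on $T$.

**Theorem 1.** *Let $D$ and $V$ be as in Proposition 2.1. For every $T>0$, the kernel of $L$ is spanned by $\omega$, and*
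$$\kappa(\xi)=\kappa\,|\xi|^2\qquad\text{with}\qquad 0<\kappa<\infty .$$
*Moreover, with constants independent of $T$,*
$$\frac cT\le\kappa\le\frac CT\quad\text{for }T\ge1,\qquad\qquad e^{c/T}\le\kappa\le e^{C/T}\quad\text{for small }T. \tag{3.1}$$

**Remark.** By Fubini's theorem, the conclusions hold for almost every pair $(D,V)\in\mathcal D\times\mathcal V$ with $D$ stable and satisfying (K). They also hold for classical statistics, $w=T/\omega$, except that $\kappa$ is then exactly proportional to $1/T$.

We turn to the diffusive scaling of (1.1),
$$\epsilon^2\partial_t\phi^\epsilon+\epsilon\,v\cdot\nabla_x\phi^\epsilon=-L\phi^\epsilon,\qquad\phi^\epsilon(0)=\phi_0. \tag{3.2}$$
A change $\Theta$ of the temperature corresponds to $\phi=\Theta\omega/T^2$, and the heat capacity is $c_T=\|\omega\|^2_{\mathcal H}/T^2$.

**Theorem 2.** *Let $D$ and $V$ be as in Proposition 2.1, and let $\phi_0\in L^2(\mathbb R^3;\mathcal H)$. Let $\Theta$ solve*
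$$c_T\,\partial_t\Theta=\kappa\,\Delta\Theta,\qquad\Theta(0,x)=\langle\omega,\phi_0(x)\rangle/c_T .$$
*Then, for every $t>0$, $\phi^\epsilon(t)\to\Theta(t)\,\omega/T^2$ in $L^2(\mathbb R^3;\mathcal H)$ as $\epsilon\to0$. The current obeys Fourier's law:*
$$\epsilon^{-1}\langle J_\xi,\phi^\epsilon\rangle\to-\kappa\,\xi\cdot\nabla\Theta\quad\text{weakly in }L^2(\mathbb R_+\times\mathbb R^3).$$

Finally, we drop the cubic symmetry. Let $\Lambda$ be any lattice, and consider
$$K_x=K_x^0+\gamma_x\,x\otimes x,\qquad 0<|x|\le R. \tag{3.3}$$
The matrices $K^0_x=K^0_{-x}\ge0$ are fixed and may be zero. The numbers $\gamma_x=\gamma_{-x}>0$ are the stiffnesses of central springs.

**Theorem 3.** *Let $R$ be large enough, depending only on $\Lambda$. For almost every choice of the $\gamma_x$ in* (3.3), *we have $\kappa(\xi)=\infty$ for every vertex $V$, every $T>0$ and every $\xi\neq0$.*

**Remark.** Near the face-centred example of Section 2, there is an open set of $D\in\mathcal D$ with all $K_x>0$. Theorem 1 applies to almost all of them, and each can serve as $K^0$ in (3.3). Thus an arbitrarily weak breaking of the cubic symmetry can make the three-phonon conductivity infinite. We make no claim about intermediate symmetry classes, about cubic crystals violating (K), or about crystals with several atoms per cell.

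## 4. Proofs

**Proof of Theorem 1.** Since $\mathcal H\subset L^2(dk)$, the kernel is given by Proposition 2.1(b). The current $J_\xi$ is odd, so $\langle J_\xi,\omega\rangle=0$. Also $|w^2J_\xi|\le C/|k|$, which is square integrable in three dimensions. Hence, by (2.4),
$$|\langle J_\xi,\phi\rangle|\le C\,\|w^2J_\xi\|_{L^2}\,Q(\phi)^{1/2}. \tag{4.1}$$
It follows that
$$J_\xi=L^{1/2}g_\xi,\qquad g_\xi\perp\omega,\qquad\kappa(\xi)=T^{-2}\|g_\xi\|^2. \tag{4.2}$$
This is a finite, positive definite, $G$-invariant quadratic form in $\xi$. So it equals $\kappa|\xi|^2$.

To prove (3.1), take $|\xi|=1$ and indicate the temperature by a subscript. We use (2.4) at $T=1$ only.

For $T\ge1$ we have $w_T\asymp Tw_1$, and so $Q_T\asymp T^3Q_1$. Then $|\langle J_\xi,\phi\rangle|\le CT^{1/2}Q_T(\phi)^{1/2}$, which gives $\kappa\le C/T$. The test function $\operatorname{sign}(\xi\cdot v)1_{|k|\ge\delta}$ has $\langle J_\xi,\phi\rangle\ge cT^2$ and $Q_T\le CT^3$. This gives the lower bound.

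For small $T$ we have $e^{-C/T}\le w_T/w_1\le1$. This gives $\kappa\le e^{C/T}$ in the same way.

For the lower bound, we follow Peierls and use the crystal momentum as a test function. Take $\phi_j(k)=(\xi\cdot k)\chi(k)$, where $\chi$ is a smooth cutoff of small support, equal to $1$ for $|k|\le\delta$. Then $\Phi+\Phi'+\Phi''=0$ unless some mode has wave number larger than $\delta$. For that mode, $w_T/w_1\le Ce^{-c/T}$. By Lemma 2.2(b), $Q_T(\phi)\le Ce^{-c/T}$.

Put $S(\omega)=\int_\omega^\infty w_T(u)^2u\,du$. This is $T^2$ times a fixed, positive, exponentially decreasing function of $\omega/T$. Integrating by parts,
$$\langle J_\xi,\phi\rangle=\sum_j\int S(\omega_j)\;\xi\cdot\nabla\big((\xi\cdot k)\chi\big)\,dk\ge cT^5-Ce^{-c/T}.$$
Since $\kappa\ge T^{-2}\langle J_\xi,\phi\rangle^2/Q_T(\phi)$, the claim follows. $\square$

**Proof of Theorem 2.** There is no spectral gap to rely on, so we use a resolvent argument in the spirit of [KV]. After a Fourier transform in $x$, (3.2) is solved by the contraction semigroup $e^{-t\mathcal L_\epsilon}$, where
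$$\mathcal L_\epsilon=\epsilon^{-2}L+i\epsilon^{-1}p\cdot v .$$

Fix $p$, $\lambda>0$ and $f\in\mathcal H$. Put $u_\epsilon=(\lambda+\mathcal L_\epsilon)^{-1}f$ and $\psi_\epsilon=\epsilon^{-1}L^{1/2}u_\epsilon$. Then
$$\lambda\|u_\epsilon\|^2+\|\psi_\epsilon\|^2=\operatorname{Re}\langle u_\epsilon,f\rangle. \tag{4.3}$$
Along a subsequence, $u_\epsilon\rightharpoonup\vartheta\omega$ and $\psi_\epsilon\rightharpoonup\psi\perp\omega$.

Multiply the resolvent equation by $\epsilon$ and pair it with $\chi$ in the domain of $L$. In the limit,
$$\langle L^{1/2}\chi,\psi\rangle=-i\vartheta\langle\chi,J_p\rangle=-i\vartheta\langle L^{1/2}\chi,g_p\rangle .$$
Thus $\psi=-i\vartheta g_p$. Pairing the resolvent equation with $\omega$ instead gives $\lambda\langle\omega,u_\epsilon\rangle+i\langle g_p,\psi_\epsilon\rangle=\langle\omega,f\rangle$. Hence
$$\vartheta=\frac{\langle\omega,f\rangle}{\|\omega\|^2(\lambda+\nu)},\qquad\nu=\frac{\kappa|p|^2}{c_T}. \tag{4.4}$$
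So the weak limits are unique. The right side of (4.3) tends to $\lambda\|\vartheta\omega\|^2+\|\psi\|^2$, and therefore the convergence is strong.

Take $f=(\lambda+\nu)\omega$. Then $u_\epsilon\to\omega$ and $(\mathcal L_\epsilon-\nu)u_\epsilon\to0$. Duhamel's formula gives $e^{-t\mathcal L_\epsilon}\omega\to e^{-t\nu}\omega$.

If $f\perp\omega$, then $e^{-\tau L}f\to0$ as $\tau\to\infty$, while
$$\|e^{-\epsilon^2\tau\mathcal L_\epsilon}-e^{-\tau L}\|\le C\epsilon\tau|p| .$$
By contractivity, $e^{-t\mathcal L_\epsilon}f\to0$ for every $t>0$. Dominated convergence in $p$ proves the first claim.

The Fourier transform of the current is $\langle g_\xi,\epsilon^{-1}L^{1/2}\hat\phi^\epsilon\rangle$. By the energy identity, its norm in $L^2(dt)$ is at most $C\|\hat\phi_0(p)\|$. Its Laplace transform is $\langle g_\xi,\psi_\epsilon\rangle$ with $f=\hat\phi_0(p)$, which tends to $-i\vartheta T^2\kappa\,\xi\cdot p$. By (4.4), this is the Laplace transform of $-i\kappa(\xi\cdot p)\hat\Theta$. So we have weak convergence for each $p$, and dominated convergence finishes the proof. $\square$

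For Theorem 3 we need an elementary fact, valid for $R$ large enough.

**(S)** *If $\Lambda'$ is a proper subgroup of $\Lambda$, then the vectors $x\in\Lambda\setminus\Lambda'$ with $|x|\le R$ generate $\Lambda$, and the matrices $x\otimes x$ span the symmetric matrices.*

Indeed, fix a basis $b_1,b_2,b_3$ of $\Lambda$ and an element $b\notin\Lambda'$ of it. Either $b_i$ or $b_i+b$ is outside $\Lambda'$, which gives the first claim. For any $x$, at least three of the points $x+mb$, $0\le m\le5$, are outside $\Lambda'$. A quadratic form vanishing at these points vanishes at $x$. Taking $x=b_i$ and $x=b_i+b_j$ gives the second claim.

Let $A(q)=\frac12\sum_x(q\cdot x)^2K_x$ be the acoustic tensor, with eigenvalues $c_1(q)^2\le c_2(q)^2\le c_3(q)^2$. Put $\epsilon_n=2^{-n}$ and
$$N(\epsilon)=\big|\{k:\ \min(\omega_2-\omega_1,\ \omega_3-\omega_2)\le\epsilon\}\big| .$$

**Proposition 4.1.** *Assume* (3.3). *Suppose that each of $D$ and $A$ has simple spectrum at some point. Then, for every $V$, $T$ and $\xi\ne0$, there are $c$, $C$ and $n_0$ such that*
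$$\kappa(\xi)\ge c\sum_{n\ge n_0}\frac{\epsilon_n^2}{N(C\epsilon_n)}. \tag{4.5}$$

**Proof.** By analyticity, both spectra are simple almost everywhere. Define
$$B(k)e=\big(2^{-1/2}(e^{ik\cdot x}-1)K_x^{1/2}e\big)_x .$$
Then $D=B^*B$. Moreover $B(k+k')=B(k)+U_kB(k')$, where $U_k$ is the unitary multiplication by $e^{ik\cdot x}$.

*No collision has all three modes in the top branch.* This kind of restriction goes back to Peierls; see also [LHN]. Suppose that $\omega_3(k+k')=\omega_3(k)+\omega_3(k')$ with $k,k'\neq0$, and let $e=e_3(k+k')$. Equality in the triangle inequality gives $B(k)e=\mu U_kB(k')e$ with $\mu>0$. So
$$1-e^{-ik\cdot x}=\mu(e^{ik'\cdot x}-1)\qquad\text{whenever }K_xe\ne0 .$$
The real parts of the two sides have opposite signs, so both vanish. Then $B(k)e=0$, which contradicts stability.

*The lower branches are slower than the fastest sound.* Choose a unit vector $\hat q_0$ close to $\xi/|\xi|$, with $c_3(\hat q_0)>c_2(\hat q_0)$. We claim that there are $\eta>0$ and a spherical cap around $\hat q_0$ such that
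$$|\omega_j(y+r\hat q)-\omega_j(y)|\le(c_3(\hat q)-\eta)|r|\qquad(j=1,2) \tag{4.6}$$
for all $y$, all $r$, and all $\hat q$ in the cap.

It suffices to bound $\hat q\cdot\nabla\omega_j$ from above at simple modes, since $\omega_j$ is even and Lipschitz. There, $\hat q\cdot\nabla\omega_j(y)=\operatorname{Re}\langle X,Y\rangle$, with $e=e_j(y)$ and
$$X_x=\frac{1-e^{-iy\cdot x}}{\sqrt2\,\omega_j(y)}K_x^{1/2}e,\qquad Y_x=\frac{i\,\hat q\cdot x}{\sqrt2}K_x^{1/2}e .$$
We have $|X|=1$ and $|Y|\le c_3(\hat q)$.

If the claim failed, there would be $j\le2$ and sequences $\hat q_n\to\hat q_0$ and $y_n$, with $e_j(y_n)\to e$, along which $X-Y/c_3(\hat q_0)\to0$. For each $x$ with $x\cdot e\ne0$ and $|x|\le R$, this means
$$\frac{1-e^{-iy_n\cdot x}}{\omega_j(y_n)}\to\frac{i\,\hat q_0\cdot x}{c_3(\hat q_0)} .$$
By (S), these $x$ generate $\Lambda$. So the real parts give $y_n\to0$, and the imaginary parts give $y_n/\omega_j(y_n)\to\hat q_0/c_3(\hat q_0)$. Hence $c_j(\hat q_0)=c_3(\hat q_0)$, a contradiction.

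*Long fast waves rarely collide.* Let $\mathcal A_n$ be the set of modes $(q,3)$ with $\hat q$ in the cap and $\epsilon_{n+1}<|q|\le\epsilon_n$. Shrink the cap and take $n_0$ large. Then, in the corresponding cone and for $|q|\le\epsilon_{n_0}$,
$$\xi\cdot\nabla\omega_3\ge c,\qquad \hat q\cdot\nabla\omega_3\ge c_3(\hat q)-\eta/2 .$$

Consider a collision of $(q,3)\in\mathcal A_n$ with $(y,a')$ and $(z,a'')$. One partner is not in the top branch, say $|a'|\le2$. If $a'$ and $a''$ are both negative, then $|z|\le C\epsilon_n$. If they have opposite signs, (4.6) shows that $|a'|\ne|a''|$ and that
$$|\omega_{|a'|}(z)-\omega_{|a''|}(z)|\le2\omega_3(q).$$
In both cases, $z$ lies in the set whose measure is $N(C\epsilon_n)$.

For fixed $z$ and $\hat q$, the resonance function
$$r\mapsto\omega_3(r\hat q)+\Omega_{a'}(-z-r\hat q)+\Omega_{a''}(z)$$
has slope at least $\eta/2$, by (4.6). Integrating first in $r$ and using (2.2), we find that the collisions of the modes in $\mathcal A_n$ have $\rho$-measure at most $C\epsilon_n^2N(C\epsilon_n)$.

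Now take a finite sum $\phi=\sum a_n1_{\mathcal A_n}$ with $a_n\ge0$. By the symmetries of $\rho$,
$$Q(\phi)\le C\sum a_n^2\epsilon_n^2N(C\epsilon_n),\qquad\langle J_\xi,\phi\rangle\ge c\sum a_n\epsilon_n^2 .$$
The choice $a_n=1/N(C\epsilon_n)$ gives (4.5). $\square$

**Proof of Theorem 3.** For $k\ne0$, consider the linear map
$$\gamma\mapsto|k|^{-2}\sum_x\gamma_x(1-\cos k\cdot x)\,x\otimes x .$$
Its coefficients vanish exactly on a proper subgroup of $\Lambda$. The same is true of each of its limits as $k\to0$. By (S), all these maps are onto the symmetric matrices, and by compactness they are uniformly so. In particular, the hypotheses of Proposition 4.1 hold for almost every $\gamma$.

Let $\gamma$ be uniformly distributed in a compact box of positive spring constants. Then $D(k)/|k|^2$ has bounded support and a bounded density, uniformly in $k$.

In a bounded set of real symmetric matrices, those with two eigenvalues within distance $\tau$ have measure at most $C\tau^2$. This follows from the Vandermonde factor in the volume element. If two frequencies at $k$ differ by at most $\epsilon$, then two eigenvalues of $D(k)/|k|^2$ differ by at most $C\epsilon/|k|$. Therefore
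$$\mathbb E\,N(\epsilon)\le C\epsilon^2\int\frac{dk}{|k|^2}\le C\epsilon^2 .$$
By Fatou's lemma, almost surely
$$\liminf_{M\to\infty}\frac1M\sum_{n\le M}\frac{N(\epsilon_n)}{\epsilon_n^2}<\infty .$$
The Schwarz inequality then gives $\sum_n\epsilon_n^2/N(\epsilon_n)=\infty$. Since $N$ is monotone, a shift of the index shows that the series (4.5) diverges. Countably many boxes cover all spring constants. $\square$

**Proof of Lemma 2.2.** Fix a $G$-invariant trigonometric polynomial $\mathsf p(k)\asymp|k|^2$. Let $\mathcal S$ be the space of scalar functions $s$ with $sI\in\mathcal D$. We choose $R_0$ large enough for the finitely many constructions below.

*Interpolation.* The product $\prod_{k'}\mathsf p(k-k')^2$ vanishes to fourth order on a given finite set, and nowhere else. Multiplying it by a polynomial of bounded degree, we can prescribe its 2-jet at any other point. Hence polynomials of bounded degree interpolate arbitrary 2-jets at a bounded number of points. By interpolating on entire orbits and averaging over the group, we obtain the following two statements.

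- **(I1)** At up to 14 nonzero points in distinct $G$-orbits, an element of $\mathcal D$ or of $\mathcal S$ can be given any 2-jets compatible with the stabilizers.
- **(I2)** Take up to 7 triples $(k,y,z)$ of nonzero points, with trivial stabilizers and distinct orbits under $G\times S_3$. An element of $\mathcal V^0$ can be given any values at these triples.

For (I2), we use multiples of $\mathsf p(k)\mathsf p(y)\mathsf p(z)$.

By (I1), the discriminant of almost every $D_0\in\mathcal D$ is not identically zero. Fix such a $D_0$, and put $D=D_0+sI$ with $s\in\mathcal S$. The eigenvectors and multiplicities do not depend on $s$, and each $\omega_j^2$ is shifted by $s$. By Fubini's theorem, it suffices to prove (a) and (b) for almost every $s$ for which $D$ is stable.

(a) We count dimensions, using the formula for the dimension of a semialgebraic set in terms of the base and fibres of a projection [vdD, Ch. 4]. Fix $a',a''$, and write $z_i=-k-y_i$. Call $(y_1,\dots,y_7)$ *separated* if the seven sets $Gy_i\cup Gz_i$ are pairwise disjoint and avoid $0$ and $Gk$. Given the earlier points, this excludes only finitely many values of each $y_i$. So if $\dim Z\ge2$, the separated tuples in $Z^7$ have dimension at least 14.

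Let $Z(u,k,E,e)\subset\mathbb T^3$ be a semialgebraic family, with parameter $u\in\mathbb R^n$. Let $\mathcal Y$ be the set of $(u,k,E,e,y_1,\dots,y_7)$ such that the tuple is separated and lies in $Z(u,k,E,e)^7$. We conclude:

$(*)$ *If $\dim\mathcal Y\le n+13$, then for almost every $u$ all the sets $Z(u,k,E,e)$ have dimension at most one.*

The variables $(k,E,e)$ range over a set of dimension six. We apply $(*)$ twice.

First take $u=s$. Let $X_k$ be the set of $y$ such that $y$ or $z$ has a multiple eigenvalue or a nontrivial stabilizer, or such that $z\in Gy$. This set does not depend on $s$. It has dimension at most two, since $z=gy$ means $(1+g)y=-k$, and $k\ne0$. Let $Z$ consist of the resonant points that lie in $X_k$ or violate condition 1 or 2.

Fix $(k,E,e)$ and a separated tuple. By (I1), the following are independent linear coordinates on $\mathcal S$: the values of $s$ on the orbits of $y_i,z_i$ for $y_i\in X_k$, and its 2-jets at $y_i,z_i$ for $y_i\notin X_k$.

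If $y_i\in X_k$, the equation $F(y_i)=0$ has codimension at least one. This is clear when $y_i$ and $z_i$ lie in different orbits. Otherwise, $F=E\pm\sqrt{d+\tau}\pm\sqrt{d'+\tau}$, where $\tau=s(y_i)$ and $d,d'$ are eigenvalues of $D_0(y_i)$. This analytic function of $\tau$ tends to $E\ne0$ or to $\pm\infty$ as $\tau\to\infty$. So it has finitely many zeros.

If $y_i\notin X_k$, the 2-jets of $\Omega_{a'}$ at $y_i$ and of $\Omega_{a''}$ at $z_i$ are free coordinates. Resonance is one condition on the values. The failure of condition 1 or 2 is a further condition on the derivatives. So the codimension is at least two.

The part of $\mathcal Y$ where exactly $m$ of the points lie in $X_k$ therefore has dimension at most
$$\big[6+2m+3(7-m)\big]+\big[n-m-2(7-m)\big]=n+13 .$$

Now fix $s$ outside the exceptional set given by $(*)$, and take $u=V-V_0\in\mathcal V^0$. Let $Z$ consist of the resonant points outside $X_k$ that satisfy conditions 1 and 2 but violate condition 3. For fixed $(k,E)$, these points lie on a surface that does not depend on $V$.

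For a separated tuple, the points $k,y_i,z_i$ lie in three distinct $G$-orbits, and $y_i$ has trivial stabilizer. So (I2) applies, and the vanishing of the seven vertices has codimension seven. Thus $\dim\mathcal Y\le6+14+n-7=n+13$. This proves (a).

(b) Put $F=\Omega+\Omega'+\Omega''$, regarded as a function of $(k,y,s)$. Since $\Gamma$ is bounded, it suffices to show that the measure $\delta(F)\,dk\,dy\,ds$ is finite near each zero of $F$ with $(k,y,z)\ne0$. The claim then follows by compactness and Fubini's theorem.

The derivative of $F$ in a direction $\sigma\in\mathcal S$ is
$$\partial_\sigma F=\frac{\sigma(k)}{2\Omega}+\frac{\sigma(y)}{2\Omega'}+\frac{\sigma(z)}{2\Omega''}.$$
Suppose first that $k,y,z$ are all nonzero. If one of them is alone in its orbit, (I1) gives a $\sigma$ with $\partial_\sigma F\ne0$. Otherwise all three lie in one orbit. Then $F=0$ implies
$$\Omega\Omega'+\Omega\Omega''+\Omega'\Omega''=-\tfrac12(\Omega^2+\Omega'^2+\Omega''^2)\ne0,$$
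so any $\sigma$ with $\sigma(k)\ne0$ will do. Integrating first along $\sigma$, we see that $\int\delta(F)\,ds$ is locally bounded.

Suppose next that $k=0$ and $y=-z\ne0$. At nearby points, use the direction
$$\sigma(\cdot)=\mathsf p(\cdot)\prod_{g\in G}\mathsf p(g\,\cdot-y)\,\mathsf p(g\,\cdot-z).$$
It vanishes at $y$ and $z$, and it gives $|\partial_\sigma F|\ge c|k|$. Thus $\int\delta(F)\,ds\le C/|k|$, which is integrable. The cases $y=0$ and $z=0$ are the same.

(c) By (I1), $d_T\ne d_L$ for almost every $D$. Also by (I1), we may add to $D$ an element whose 2-jet at $k_*$ is
$$r^2(\alpha_3'\cos2\theta\,\sigma_3+\alpha_1'\sin2\theta\,\sigma_1),$$
placed in the upper $2\times2$ block. This leaves $d_T$ and $d_L$ unchanged and shifts $\alpha_i$ by $\alpha_i'/(2\sqrt{d_T})$. So $\alpha_1\alpha_3\ne0$ almost everywhere.

The numbers $\beta_1,\beta_3$ are linear in $V$. It remains to find one element of $\mathcal V^0$ for which both are nonzero. Let $M^0(e,q)$ be the form (2.6) with $\beta_1=\beta_3=1$, extended by zero to $\mathbb R^3$. It is symmetric in $e$ and $q$.

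Choose real trigonometric polynomials $l$ and $\chi$ as follows. The vector $l$ satisfies $l(k)=k+O(|k|^2)$. The scalar $\chi$ equals $1$ at $k_*$, vanishes on the rest of $Gk_*$, and is $O(|k|^2)$ at $0$. Average
$$M^0(e,l(k))(e',e'')\,\chi(y)\,\chi(-z)$$
over $G\times S_3$. The terms in which $k$ appears in a factor $\chi$ are $O(|k|^2)$, so the average lies in $\mathcal V^0$. Only the stabilizer of $(0,k_*,-k_*)$ contributes to $M$, and each of its elements contributes $M^0$. Hence $\beta_1=\beta_3>0$ for this vertex. $\square$
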